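\documentclass[12pt]{article}
\usepackage[centertags]{amsmath}
\usepackage{amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\dirac}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\s}{\mathfrak s}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Per}{Per}
\newcommand{\hK}{hyperK\"ahler }

\begin{document}

\title{Nonlinear Dirac operator and Seiberg--Witten theory.}
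\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Harmonic spinors with values in the Taub--NUT space, or in a Lee--Weinberg--Yi space,
are shown to give invariants of manifolds of dimension three and four. On a closed
4--manifold their moduli space maps properly to the space of harmonic self--dual
forms, and the degree of this map is the Seiberg--Witten invariant. On a rational
homology 3--sphere a Floer homotopy type of the nonlinear Dirac operator is constructed
and identified with the Seiberg--Witten Floer spectrum. Existence theorems for harmonic
spinors follow.
\end{abstract}

\section{Introduction.}

A \hK manifold with an action of $Sp(1)$ permuting its complex structures can serve as
the fibre of a spinor bundle. Taubes~\cite{Taubes:99} and
Pidstrygach~\cite{Pidstrygach} studied the resulting nonlinear Dirac operator in order
to obtain invariants of manifolds of dimension three and four. Haydys~\cite{Haydys:08}
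showed that its zeros, called harmonic spinors or Fueter sections, are twisted solutions
of the Cauchy--Riemann--Fueter equation. Hohloch, Noetzel and Salamon~\cite{HNS} built a
Floer theory on this equation for compact flat targets, and Donaldson and
Segal~\cite{DS} proposed counts of its solutions as weights in higher--dimensional gauge
theory.

For curved targets most of the work has been on compactness. Sequences of solutions
may bubble or become singular~\cite{Walpuski,BT}, and they may diverge to infinity in
the fibre~\cite{EL}. Some of these phenomena have been excluded for particular
targets~\cite{Esfahani,DR,AB}. The closest work to ours is that of Esfahani and Santiago
Alvarez~\cite{ES}. They proved that over the product of a surface and a circle the
Taub--NUT bundle has the same space of harmonic spinors as the linear spinor bundle, and
asked whether this holds over every closed spin 3--manifold. To our knowledge, no
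nontrivial invariant of the source manifold has so far been obtained by counting
harmonic spinors with a curved fibre.

We construct and compute such invariants for the Taub--NUT space and its
higher--dimensional versions, which are moduli spaces of monopoles on $\R^3$.
Section~\ref{Sect_TN} puts the Dirac operator in an explicit form and gives the local
estimates. In Section~\ref{Sect_Four} we prove that the count of harmonic spinors with
prescribed period on a closed 4--manifold is the Seiberg--Witten invariant
(Theorem~\ref{Thm_Degree}). If $b_1=0$, the spinor is the only unknown, so the nonlinear
Dirac operator by itself detects exotic smooth structures. In Section~\ref{Sect_Floer}
we construct its Floer theory on every rational homology 3--sphere and prove that the
result is Manolescu's spectrum (Theorem~\ref{Thm_Floer}). In particular, its equivariant
homology is monopole Floer homology. This gives a lower bound of Arnold type for the
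number of harmonic spinors, and a negative answer to the question of~\cite{ES}.

Several ideas are borrowed. Proposition~\ref{Prop_Formula} is an explicit case of
Haydys' description of harmonic spinors with values in a \hK quotient~\cite{Haydys:12}.
Weitzenb\"ock formulae for nonlinear Dirac operators appear
in~\cite{Taubes:99,Pidstrygach,Schumacher}. The use of a bounded subharmonic function to
exclude singularities is classical for harmonic maps. Our Floer theory is defined by the
Conley index, following Manolescu~\cite{Manolescu:03}; for flat targets a
finite--dimensional reduction was used in~\cite{GH}. Unlike in those papers, our
nonlinearity enters the principal symbol, and Lemma~\ref{Lem_Approx} is needed to handle
this. A different link between the Taub--NUT space and Seiberg--Witten invariants,
through Rozansky--Witten theory, is known in physics~\cite{BlauThompson}.

\section{Taub--NUT spinors.}\label{Sect_TN}

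\textbf{Algebraic preliminaries.} All scalar products are real, and $(a,b,c)$ stands for
a cyclic permutation of $(1,2,3)$. Let $e^0,\dots,e^3$ be an oriented orthonormal
coframe of $\R^4$ and put $\om_a=e^0\wedge e^a+e^b\wedge e^c$. Write $\gamma$ for the
Clifford multiplication on $W^+\oplus W^-$ and $\gamma_k=\gamma(e^k)$. Thus
$\gamma_k^2=-1$, $\gamma(e^k\wedge e^l)=\gamma_k\gamma_l$ for $k\ne l$, and
anti--self--dual forms act trivially on $W^+\cong\mathbb C^2$. The operators
$I_a=\gamma_0\gamma_a=\frac12\gamma(\om_a)$ make
\begin{equation*}
V=W^+\oplus\dots\oplus W^+\qquad (n\text{ summands})
\end{equation*}
a quaternionic vector space. The torus $\T=(S^1)^n$ acts on the summands by scalars. Its
infinitesimal action at $\psi\in V$ and its moment map are
\begin{gather*}
K:\R^n\to V,\quad Kt=(it_j\psi_j)_j,\\
\mu=\sum_a m_a\om_a\in\Lambda^2_+\otimes\R^n,\quad
m_a=\bigl(\tfrac12\ip{iI_a\psi_j}{\psi_j}\bigr)_j.
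\end{gather*}
We have $|\mu_j|=|\psi_j|^2/\sqrt2$, and the differential of $m_a$ is $T_a=(I_aK)^*$.
Since $K^*I_aK=0$, the images of $K$, $I_1K$, $I_2K$ and $I_3K$ are mutually orthogonal.

For a symmetric $n\times n$ matrix $\la\ge0$ define endomorphisms of $V$, depending on
$\psi$, by
\begin{equation*}
N=2K\la K^*,\qquad G=1+\sum_aI_aNI_a^{-1},\qquad Q=(1+N)^{-1}G.
\end{equation*}
As $GN=NG=N$, both $G$ and $Q$ are symmetric and positive definite.

\begin{proposition}\label{Prop_HK}
The metric $g=\ip{Q\,\cdot}{\cdot}$ and the endomorphisms $\tilde I_a=G^{-1}I_aG$ form a
\hK structure on $V$. The linear action of $Sp(1)$ is permuting and that of $\T$ is
triholomorphic. The K\"ahler forms are $\ip{\Om_a\,\cdot}{\cdot}$, where
\begin{equation}\label{Eq_Omega}
\Om_a=Q\tilde I_a=I_a+2T_c^*\la T_b-2T_b^*\la T_c.
\end{equation}
\end{proposition}

\begin{proof}
The quaternionic relations give
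\begin{equation*}
I_aG=(1+N)I_a+I_cNI_b^{-1}-I_bNI_c^{-1},
\end{equation*}
and $N$ annihilates the images of the last two terms. This proves~(\ref{Eq_Omega}).
Hence $\Om_a$ is skew, and the corresponding 2--form differs from a constant one by
$2\sum\la_{jk}\,dm_{b,j}\wedge dm_{c,k}$. The three forms are therefore closed, so the
structure is \hK by~\cite[Lemma~6.8]{Hitchin}. The statements on the actions hold because
$N$ and $G$ are equivariant under $Sp(1)\times\T$.
\end{proof}

Denote this manifold by $M_\la$. It is the \hK quotient of $V\times\mathbb H^n$ by the
action $t\cdot(\psi,q)=(e^{iLt}\psi,q+t)$ of $\R^n$, where $L=(2\la)^{1/2}$. Indeed, the
slice $\mathrm{Re}\,q=0$ identifies the quotient with $V$. The horizontal lift of a
tangent vector $v$ has $V$--component $h=(1+N)^{-1}v$ and squared length
$\ip{(G+N)h}{h}=\ip{Qv}{v}$. The complex structures agree because $G+N=G(1+N)$ commutes
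with each $I_a$. Thus $M_0$ is flat, while for $\la>0$ one obtains the Taub--NUT space if
$n=1$ and the Lee--Weinberg--Yi spaces in general~\cite{GRG}. Among the latter are the
relative moduli spaces of $SU(n+2)$--monopoles of charge $(1,\dots,1)$~\cite{LWY}.

\medskip

\textbf{The nonlinear Dirac operator.} Let $Z$ be an oriented Riemannian 4--manifold
with $Spin^c$--structures $\s_1,\dots,\s_n$ and $Spin^c$--connections
$B=(B_1,\dots,B_n)$. Forms will take values in $\R^n$, and the $j$th component acts on
the $j$th spinor. For a 1--form $\alpha$ let $B+\alpha$ be the connection
$\nabla^B+i\alpha$. Let $2iF_B$ be the curvature of the determinant lines, so that
$F_{B+\alpha}=F_B+d\alpha$. The linear Dirac operator is denoted by $D_B$.

The associated bundle with fibre $M_\la$ is the sum of the positive spinor bundles of
the $\s_j$, with a new \hK structure on each fibre. By~\cite[Section~3]{Haydys:08} a
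section $\psi$ is harmonic if and only if\footnote{the frame used in~\cite{Haydys:08} is
$(e_0,-e_1,-e_2,-e_3)$}
\begin{equation}\label{Eq_Fueter}
\nabla^B_0\psi-\sum_a\tilde I_a\nabla^B_a\psi=0.
\end{equation}
Multiplying by $\gamma_0G$, we may take the Dirac operator to be
\begin{equation*}
\dirac^\la_B\psi=\sum_{k=0}^3\gamma_k\,G(\psi)\,\nabla^B_k\psi.
\end{equation*}
This operator is quasilinear and elliptic, with symbol $\gamma(\xi)G$. From now on $\mu$
means the self--dual form $\mu(\psi)$ on $Z$.

\begin{proposition}\label{Prop_Formula}
One has $\dirac^\la_B\psi=D_A\psi$, where $A=B+2\la\,d^*\mu$.
\end{proposition}

\begin{proof}
By the definition of $G$,
\begin{equation*}
(G-1)\nabla^B_k\psi=2\sum_aI_aK\la\,T_a\nabla^B_k\psi=i\gamma(\la\nabla_k\mu)\psi.
\end{equation*}
On $W^+$ we have $\gamma(\xi)\gamma(\om)=-2\gamma(\imath_\xi\om)$ for self--dual $\om$, as
one checks for $\xi=e^0$ and $\om=\om_a$. Consequently
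$\sum_k\gamma_k\gamma(\la\nabla_k\mu)=2\gamma(\la\,d^*\mu)$.
\end{proof}

Let $s$ be the scalar curvature and $\Delta=dd^*+d^*d$. On self--dual forms write
$\Delta=\nabla^*\nabla+\mathcal R$.

\begin{proposition}\label{Prop_W}
If $\dirac^\la_B\psi=0$, then $f=\frac12|\psi|^2+\ip{\la\mu}{\mu}$ satisfies
\begin{equation}\label{Eq_W}
\Delta f+|\nabla^A\psi|^2+2\ip{\la\nabla\mu}{\nabla\mu}+2\ip{\la\mathcal R\mu}{\mu}
+\frac s4|\psi|^2+2\ip{F_B^+}{\mu}=0.
\end{equation}
\end{proposition}

\begin{proof}
Since $\Delta=2d^+d^*$ on self--dual forms, $F_A^+=F_B^++\la\Delta\mu$. Moreover
$\ip{i\gamma(F_A^+)\psi}{\psi}=2\ip{F_A^+}{\mu}$. The Lichnerowicz formula for $D_A$
therefore gives
\begin{equation*}
\tfrac12\Delta|\psi|^2=-|\nabla^A\psi|^2-\tfrac s4|\psi|^2-2\ip{F_B^+}{\mu}
-2\ip{\la\Delta\mu}{\mu}.
\end{equation*}
The last term cancels upon adding
\begin{equation*}
\Delta\ip{\la\mu}{\mu}=2\ip{\la\Delta\mu}{\mu}-2\ip{\la\mathcal R\mu}{\mu}
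-2\ip{\la\nabla\mu}{\nabla\mu}.\qedhere
\end{equation*}
\end{proof}

\textbf{Regularity.} Below $C$ and $\eps$ denote positive constants that may change from
line to line.

\begin{lemma}\label{Lem_Liouville}
A bounded smooth solution $\psi:\R^4\to M_\la$ of~(\ref{Eq_Fueter}), with the flat metric
and the trivial connection, is constant.
\end{lemma}

\begin{proof}
Apply $\nabla_0+\sum\tilde I_a\nabla_a$ to~(\ref{Eq_Fueter}), using the Levi--Civita
connection of $M_\la$. This shows that $\psi$ is a harmonic map. By the monotonicity
formula $E(r)=r^{-2}\int_{|x|<r}|d\psi|_g^2$ is nondecreasing. Now
$|d\psi|\le|\nabla^A\psi|+2|\la d^*\mu||\psi|$ and $\psi$ is bounded, so~(\ref{Eq_W})
implies $-\Delta f\ge\eps|d\psi|^2_g$. The mean value $\bar f(r)$ of $f$ over the sphere
of radius $r$ then satisfies $\bar f'(r)\ge\eps E(r)/r$. As $f$ is bounded, $E$ vanishes.
\end{proof}

\begin{proposition}\label{Prop_Reg}
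Let $Z$ be closed, or a cylinder $\R\times Y$ over a closed 3--manifold. Fix a connection
$B_0$, translation invariant in the second case. Suppose that $\psi$ is smooth,
$\sup|\nabla^{B_0}\psi|<\infty$, and
\begin{equation*}
\dirac^\la_B\psi=0,\qquad 0\le\la\le C_0,\qquad|\psi|\le C_0,\qquad|B-B_0|\le C_0.
\end{equation*}
Then the $L^{10}_1$--norm of $\psi$ on any unit ball is bounded in terms of $Z$, $B_0$ and
$C_0$.
\end{proposition}

\begin{proof}
Let $o(x,r)$ be the supremum of $|\psi(y)-\psi(x)|$ over the ball of radius $r$ about $x$,
in the radial trivialization for $B_0$. Suppose that $o(x,r)\le\delta$ and rescale this
ball to unit size. The equation becomes
\begin{equation*}
\sum_k\gamma_kG(\psi(x))\,\partial_k\psi=O(\delta+r)|\partial\psi|+O(r).
\end{equation*}
The operator on the left has constant coefficients and is uniformly elliptic. For a
cut--off function $\chi$ the Calder\'on--Zygmund inequality gives
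$\|\partial(\chi\psi)\|_{L^{10}}\le C(\delta+r)\|\partial(\chi\psi)\|_{L^{10}}+C$. Fix a
small $\delta$. Then for small $r$ the rescaled $\psi$ is bounded in $L^{10}_1$ on the
ball of radius $1/2$.

It remains to find $r>0$, independent of the solution, with $\sup_xo(x,r)\le\delta$. For
each solution this supremum is continuous in $r$ and tends to zero with $r$. So if no
such $r$ exists, there are solutions $\psi_i$, radii $r_i\to0$ and points $x_i$ with
\begin{equation*}
\sup_xo_i(x,r_i)=\delta,\qquad o_i(x_i,r_i)\ge\delta/2.
\end{equation*}
Rescale by $r_i^{-1}$ about $x_i$. The above estimate applies at every centre. Hence a
subsequence converges, weakly in $L^{10}_{1,loc}$ and locally uniformly, to a bounded
nonconstant solution on $\R^4$ for some $\la\ge0$. The limit is smooth by elliptic
regularity, which contradicts Lemma~\ref{Lem_Liouville}.
\end{proof}

\begin{remark}\label{Rem_Boot}
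Higher derivatives are estimated in the usual way. If a harmonic spinor $\psi$ and
$B-B_0$ are locally bounded in $L^{10}_l$ with $l\ge1$, then the equation has H\"older
coefficients and the Schauder estimate bounds $\psi$ in $C^1$. Differentiating the
equation $l$ times, one bounds $\psi$ locally in $L^{10}_{l+1}$.
\end{remark}

\section{Harmonic spinors and the Seiberg--Witten invariant.}\label{Sect_Four}

From now on $\la$ is positive definite. Let $X$ be a closed connected oriented
Riemannian 4--manifold with $\s_j$ and $B$ as above. Denote by $\mathcal H^1$ and
$\mathcal H^+$ the spaces of $\R^n$--valued harmonic 1--forms and harmonic self--dual
forms, and by $P$ the $L^2$--projection onto $\mathcal H^+$. Let $\mathcal G$ be the group
of harmonic gauge transformations $X\to\T$.

\begin{definition}
The \textit{moduli space of harmonic spinors}, with the $C^\infty$--topology, and its
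\textit{period map} are
\begin{equation*}
\cM=\{(\alpha,\psi)\ |\ \alpha\in\mathcal H^1,\ \dirac^\la_{B+\alpha}\psi=0\}/\mathcal G,
\qquad\Per(\alpha,\psi)=P\mu(\psi)\in\mathcal H^+.
\end{equation*}
\end{definition}

If $b_1(X)=0$, then $\cM$ is simply the space of harmonic spinors for the fixed
connection $B$, divided by $\T$.

In our notation the Seiberg--Witten equations with perturbation $\zeta$ are
\begin{equation}\label{Eq_SW}
D_A\psi=0,\qquad F_A^+=\tfrac12\mu(\psi)+\zeta.
\end{equation}
For $\s_j$ their moduli space has expected dimension
$d_j=\frac14\bigl(c_1(\s_j)^2-2\chi(X)-3\,\mathrm{sign}(X)\bigr)$. Fix a homology
orientation. If $d_j$ is even and nonnegative, $SW(\s_j)$ is the integral of
$x_j^{d_j/2}$ over that moduli space, where $x_j$ is the first Chern class of the base
point fibration~\cite{Morgan}. The classes $x_j$ are defined on the space $\mathcal B^*$
of gauge equivalence classes of pairs $(A,\psi)$ in which no $\psi_j$ vanishes
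identically.

\begin{theorem}\label{Thm_Degree}
For every metric and every $B$ the map $\Per:\cM\to\mathcal H^+$ is proper. Assume
$b^+(X)>0$. For generic $(B,\eta)$ with all $\eta_j\ne0$ the fibre
$\cM_\eta=\Per^{-1}(\eta)$ is a closed oriented manifold of dimension $\sum d_j$. It is
cobordant in $\mathcal B^*$ to the product of the Seiberg--Witten moduli spaces of
$\s_1,\dots,\s_n$. In particular, if all $d_j$ are even and nonnegative,
\begin{equation}\label{Eq_Degree}
\int_{\cM_\eta}x_1^{d_1/2}\cdots x_n^{d_n/2}=SW(\s_1)\cdots SW(\s_n).
\end{equation}
If $b^+(X)=1$, the right hand side refers to the chambers of
$\zeta=F_B^+-\frac12\eta$.
\end{theorem}

Thus for the Taub--NUT fibre, when $d_1=0$ and $b^+(X)>1$, the Seiberg--Witten invariant
is the degree of the period map.

To prove the theorem we flatten the fibre and at the same time couple the spinor to a
gauge field. For $\sigma\in[0,1]$ consider the following equations for a 1--form $\alpha$
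and a spinor $\psi$:
\begin{equation}\label{Eq_Family}
d^*\alpha=0,\qquad 2d^+\alpha=\sigma(1-P)\mu+P\mu-\eta,\qquad
\dirac^{(1-\sigma)\la}_{B+\alpha}\psi=0.
\end{equation}
Since $Pd^+=0$, the middle equation is equivalent to the pair
\begin{equation*}
P\mu=\eta,\qquad 2d^+\alpha=\sigma(\mu-\eta).
\end{equation*}
For $\sigma=0$ the solutions modulo $\mathcal G$ form $\cM_\eta$. For $\sigma=1$ we obtain
$n$ independent copies of~(\ref{Eq_SW}) in the Coulomb gauge, with
$\zeta=F_B^+-\frac12\eta$.

\begin{lemma}\label{Lem_Compact}
If $(\sigma,B,\eta)$ ranges over a $C^\infty$--compact set, then the solutions
of~(\ref{Eq_Family}) modulo $\mathcal G$ form a $C^\infty$--compact set.
\end{lemma}

\begin{proof}
Integrate~(\ref{Eq_W}) for the matrix $(1-\sigma)\la$ and the connection $B+\alpha$. This
gives
\begin{equation}\label{Eq_L2}
4(1-\sigma)\ip{\la d^*\mu}{d^*\mu}_{L^2}+\sigma\|\mu-\eta\|^2_{L^2}\le C\|\mu\|_{L^1},
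\end{equation}
with $C$ independent of $\eta$. The form $\mu-\eta$ is self--dual and orthogonal to
$\mathcal H^+$, so $\|\mu-\eta\|_{L^2_1}\le C\|d^*\mu\|_{L^2}$. The left hand side
of~(\ref{Eq_L2}) is therefore at least $\eps\|\mu-\eta\|_{L^2}^2$ for all $\sigma$. Hence
$\|\mu\|_{L^2}$ and $\int_Xf$ are bounded.

Pointwise $-2\ip{d^+\alpha}{\mu}\le\sigma\ip{\eta}{\mu}\le C|\psi|^2$, so~(\ref{Eq_W})
also gives $\Delta f\le Cf$. By the mean value inequality $\sup f\le C\int_Xf$. Thus
$\psi$ is uniformly bounded. Acting by $\mathcal G$ we make the harmonic part of $\alpha$
bounded, and then the first two equations bound $\alpha$ in $L^{10}_1\subset C^0$.
Proposition~\ref{Prop_Reg} bounds $\psi$ in $L^{10}_1$. All higher derivatives are bounded
by alternating the estimate for $d^*\oplus d^+$ with Remark~\ref{Rem_Boot}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_Degree}]
Properness is the case $\sigma=0$ of Lemma~\ref{Lem_Compact}.

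Let all $\eta_j$ be nonzero. Then no component $\psi_j$ of a solution
of~(\ref{Eq_Family}) vanishes identically, and $\mathcal G$ acts freely. By
Proposition~\ref{Prop_Formula} each $\psi_j$ solves a linear Dirac equation. By unique
continuation it is nonzero on an open dense set.

Regard~(\ref{Eq_Family}) as a smooth map from $L^2_4$ to $L^2_3$, whose first component
takes values in functions of mean zero. Its zeros are smooth by Remark~\ref{Rem_Boot}. Up
to a compact operator its linearization in $(\alpha,\psi)$ is
\begin{equation*}
(d^*\oplus2d^+)\oplus\sum_k\gamma_kG\,\nabla^{B+\alpha}_k.
\end{equation*}
The straight line from $G$ to $1$ consists of positive definite endomorphisms. It gives a
gauge equivariant homotopy of Fredholm operators to $(d^*\oplus2d^+)\oplus D_{B+\alpha}$.
So the index and the orientation of the determinant line are those of Seiberg--Witten
theory.

The linearization becomes surjective if $B$ and $\eta$ are also varied. To see this, let
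$(u,\om,\phi)$ be $L^2$--orthogonal to its image; it is smooth by ellipticity. The
variations $(\delta\alpha,\delta B)=(\theta,-\theta)$ and the variations of $\eta$ do not
affect the third equation, and they show that $u=0$ and $\om=0$. The variation
$\delta B=\theta$ changes the third equation by $i\gamma(\theta)\psi$. At a point where
$\psi_j\ne0$ the vectors $i\gamma(\theta_j)\psi_j$ fill $W^-$. Hence $\phi_j$ vanishes on a
dense set, and $\phi=0$.

Now apply the Sard--Smale theorem, with $B$ varying in a Banach space of smooth
perturbations that is dense in $C^\infty$. Generic pairs $(B,\eta)$ are regular for
$\sigma=0$, and likewise for $\sigma=1$. Join a regular pair for $\sigma=0$ to a nearby
regular pair for $\sigma=1$ by a generic path along which all $\eta_j$ are nonzero. The
parametrized moduli space is an oriented manifold with boundary, and it is compact by
Lemma~\ref{Lem_Compact}. This is the required cobordism, and~(\ref{Eq_Degree}) follows.
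\end{proof}

\begin{corollary}\label{Cor_Exist}
Let $b^+(X)>1$ and $SW(\s_j)\ne0$ for all $j$. Then for every metric and every $B$ the
period map is surjective. Moreover, if $\eta\in\mathcal H^+$ and $(\alpha_r,\psi_r)$ has
period $r\eta$, then $\mu(\psi_r)/r\to\eta$ in $L^2_1$ as $r\to\infty$.
\end{corollary}

\begin{proof}
By~(\ref{Eq_Degree}) there are solutions for a dense set of pairs $(B,\eta)$, hence for
all pairs by Lemma~\ref{Lem_Compact}. For $\sigma=0$ inequality~(\ref{Eq_L2}) yields
$\|\mu(\psi_r)-r\eta\|^2_{L^2_1}\le C(1+r)$.
\end{proof}

\begin{example}
By~\cite{Taubes:94} the corollary applies to the canonical $Spin^c$--structure of any
symplectic 4--manifold with $b^+>1$. For instance, on $K3\#\overline{\mathbb{CP}}{}^2$ the
count of Taub--NUT spinors for this structure is $\pm1$. On the homeomorphic manifold
$3\mathbb{CP}^2\#20\overline{\mathbb{CP}}{}^2$, which has a metric of positive scalar
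curvature, all counts vanish.
\end{example}

\begin{remark}
For $0<\sigma<1$ the system~(\ref{Eq_Family}) is a generalized Seiberg--Witten equation in
the sense of~\cite{Taubes:99,Pidstrygach}, with target $M_{(1-\sigma)\la}$. The proof
shows that these equations also have compact moduli spaces and invariants given
by~(\ref{Eq_Degree}).
\end{remark}

\section{Floer theory of harmonic spinors.}\label{Sect_Floer}

\textbf{The action functional.} Let $Y$ be an oriented Riemannian rational homology
3--sphere with $Spin^c$--structures $\s_1,\dots,\s_n$. Choose $B_0$ with $F_{B_0}=0$ and
let $B=B_0+\beta$ be arbitrary. On $\R\times Y$ take $e^0=dt$. The linear Dirac operator
of $Y$ is then $D_B=-\sum I_a\nabla^B_a$. We write $D$ and $\nabla$ for the operators
defined by $B_0$. Put
\begin{equation*}
m=\sum m_ae^a,\qquad Tv=\sum(T_av)\,e^a,\qquad\cA v=-\sum\Om_a(\psi)\nabla_av.
\end{equation*}
Then $\mu=dt\wedge m+*m$. From~(\ref{Eq_Omega}) and $T_aK=0$ we obtain
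\begin{equation*}
-\sum\Om_a\nabla^B_a\psi=\cA\psi-T^*\beta=D_B\psi-2T^*\la*dm.
\end{equation*}
This is the $L^2$--gradient of the $\T$--invariant functional
\begin{equation*}
\cL(\psi)=\frac12\int_Y\ip{D_B\psi}{\psi}-\int_Y\ip{\la m}{*dm}.
\end{equation*}
Its critical points are the harmonic spinors on $Y$, that is, the solutions of
$\sum\tilde I_a\nabla_a^B\psi=0$. Equation~(\ref{Eq_Fueter}) on the cylinder, multiplied
by $Q$, reads $Q\dot\psi+\cA\psi-T^*\beta=0$. It is the downward gradient flow of $\cL$ for
the metric $\int_Yg$.

We again include the equation in a family. Let $\Pi$ be the $L^2$--projection onto
coclosed 1--forms. For $\sigma\in[0,1]$ form $Q$ and $\cA$ with the matrix
$(1-\sigma)\la$, and consider paths $(\alpha(t),\psi(t))$ with $d^*\alpha=0$ and
\begin{equation}\label{Eq_Flow}
\begin{aligned}
&\dot\alpha+*d\alpha-\sigma\Pi m=0,\\
&Q(\dot\psi+\sigma K\varphi)+\cA\psi-T^*\bigl((1-\sigma)\beta+\sigma\alpha\bigr)=0.
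\end{aligned}
\end{equation}
Here $\varphi(t)$ is determined by $d\varphi=-\sigma(1-\Pi)m$ and $\int_Y\varphi=0$. For
$\sigma=0$ this is the product of a linear flow and the gradient flow of $\cL$. For
$\sigma=1$ it is the product over $j$ of the Seiberg--Witten flows in the global Coulomb
gauge~\cite{Manolescu:03,LM}.

We use the $L^2_l$--norms $\|\psi\|_l=\|(1+D^2)^{l/2}\psi\|_{L^2(Y)}$, with $*d$ in place
of $D$ for coclosed forms.

\begin{lemma}\label{Lem_Cylinder}
Consider solutions of~(\ref{Eq_Flow}) that are bounded continuous maps $\R\to L^2_6$. They
are smooth, and they and all their derivatives obey bounds independent of the solution
and of $\sigma$. In particular there is $R_0$ such that
$\|(\alpha(t),\psi(t))\|_6<R_0$ for all such solutions and all $t$.
\end{lemma}

\begin{proof}
The second equation says that $\psi$ is harmonic on $\R\times Y$ for the matrix
$(1-\sigma)\la$ and the connection
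\begin{equation*}
B_\sigma=B_0+(1-\sigma)\beta+\sigma(\alpha+\varphi\,dt).
\end{equation*}
It also shows that $\psi$ has bounded continuous first derivatives. The first equation
together with $d^*\alpha=0$ is elliptic for $\alpha$, and the maps $m\mapsto\Pi m$ and
$m\mapsto\varphi$ are bounded on $L^{10}_l([t,t+1]\times Y)$. By Remark~\ref{Rem_Boot} the
solution is smooth. By the same remark it suffices to bound $\alpha$ and $\psi$ uniformly
in $L^{10}_1([t,t+1]\times Y)$.

Since $\dot\alpha-d\varphi+*d\alpha=\sigma m$, we have
$F^+_{B_\sigma}=(1-\sigma)d^+\beta+\frac12\sigma^2\mu$. Integrate~(\ref{Eq_W}) over $Y$ and
put $h(t)=\int_Yf$. The Laplacian of $\mu$ corresponds to $-\ddot m+\Delta_Ym$, whence
\begin{equation*}
\ddot h\ge4(1-\sigma)\ip{\la\Delta_Ym}{m}_{L^2}+2\sigma^2\|m\|_{L^2}^2-C\|m\|_{L^1}.
\end{equation*}
As $b_1(Y)=0$, the first two terms add up to at least $\eps\|m\|^2_{L^2}$. Also
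$h\le C(1+\|m\|^2_{L^2})$. Therefore $\ddot h\ge\eps h-C$, and a bounded function on $\R$
with this property satisfies $h\le C/\eps$. Equation~(\ref{Eq_W}) also gives
$\Delta f\le Cf$, so the mean value inequality bounds $\psi$ uniformly.

It follows that $\varphi$ is uniformly bounded. The operator $*d$ is invertible on coclosed
forms, so the bounded solution $\alpha$ of the first equation satisfies
$\sup_t\|\alpha\|_{L^2}\le C\sup_t\|m\|_{L^2}$. The elliptic estimate then bounds $\alpha$
locally in $L^{10}_1\subset C^0$. Proposition~\ref{Prop_Reg} completes the proof.
\end{proof}

\textbf{Finite--dimensional approximation.} Let $E_\nu$ and $S_\nu$ be spanned by the
eigenvectors of $*d$ on coclosed forms and of $D$ respectively, with eigenvalues in
$(-\nu,\nu]$. Denote by $p$ the $L^2$--projection onto either space. For
$(\alpha,\psi)\in E_\nu\oplus S_\nu$ apply $p$ to both equations~(\ref{Eq_Flow}). Since
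$pQ$ is positive definite on $S_\nu$, the result can be solved for
$(\dot\alpha,\dot\psi)$. It defines a smooth $\T$--equivariant local flow
$\Phi_{\nu,\sigma}$ on $E_\nu\oplus S_\nu$.

\begin{lemma}\label{Lem_Approx}
Let $\nu_i\to\infty$ and $\sigma_i\to\sigma$. Let $(\alpha_i,\psi_i)$ be trajectories of
$\Phi_{\nu_i,\sigma_i}$, defined on all of $\R$ and contained in a fixed ball of $L^2_6$.
Then a subsequence converges in $L^2_6$, locally uniformly in $t$, to a solution
of~(\ref{Eq_Flow}).
\end{lemma}

\begin{proof}
We omit the index $i$. Scalar products are taken in $L^2(Y)$, and constants are
independent of $i$ and $t$. The coefficients $Q$ and $\Om_a$ are bounded in $L^2_6$, and
$Q\ge\eps$.

First we bound $\dot\psi$. For $w\in S_\nu$ and $0\le l\le5$ integration by parts gives
\begin{equation*}
\ip{pQw}{(1+D^2)^lw}=\ip{Qw}{(1+D^2)^lw}\ge\eps\|w\|_l^2-C\|w\|_l\|w\|_{l-1},
\end{equation*}
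where the last term is absent if $l=0$. By induction $\|w\|_l\le C\|pQw\|_l$. The equation
bounds $pQ\dot\psi$ in $L^2_5$, so $\|\dot\psi\|_5\le C$.

Put $v=(1+D^2)^3\psi\in S_\nu$, so that $\|v\|_0\le C$. The operator $(1+D^2)^3$ commutes
with $p$ and has scalar principal symbol. Its commutator with a coefficient of class
$L^2_6$ is thus bounded from $L^2_5$ to $L^2$. Applying it to the equation we get
\begin{equation}\label{Eq_v}
\|p(Q\dot v+\cA v)\|_0\le C.
\end{equation}

The main point is that $\cA$ remains uniformly elliptic after projection. For any spinor
$w$, formula~(\ref{Eq_Omega}) and the quaternionic relations give the pointwise
identities
\begin{align*}
\cA w&=Dw-2(1-\sigma)\,T^*\la*d(Tw)+O(|w|),\\
TDw&=-*d(Tw)-d(K^*w)+O(|w|).
\end{align*}
Indeed, $T_bDw=\sum_aK^*I_bI_a\nabla_aw$ and $K^*I_c=-T_c$. Exact and coexact forms are
orthogonal. So the second term of $\cA w$ contributes
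$2(1-\sigma)\ip{\la*d(Tw)}{*d(Tw)}\ge0$ to $\ip{\cA w}{Dw}$, up to terms of lower order.
Hence
\begin{equation}\label{Eq_Garding}
\ip{\cA w}{Dw}\ge\|Dw\|_0^2-C\|w\|_0\|w\|_1.
\end{equation}
As $Dv\in S_\nu$, we may pair the expression in~(\ref{Eq_v}) with $Dv$ and drop $p$. The
result is
\begin{equation}\label{Eq_Space}
\|v\|_1\le C(1+\|\dot v\|_0).
\end{equation}

Next consider $q(t)=\ip{\cA v}{v}$. The $\Om_a$ are skew, so $\cA^*-\cA$ is a bounded
operator of order zero. The time derivatives of the coefficients of $\cA$ are bounded
because $\dot\psi$ is. Therefore
$\dot q=2\ip{\cA v}{\dot v}+O(\|\dot v\|_0+\|v\|_1)$. Pairing the expression
in~(\ref{Eq_v}) with $\dot v\in S_\nu$ and using~(\ref{Eq_Space}), we find
\begin{equation}\label{Eq_Riccati}
\dot q\le C-\eps\|\dot v\|_0^2,\qquad|q|\le C(1+\|\dot v\|_0).
\end{equation}
Thus $\dot q\le C-\eps q^2$. If $q^2>C/\eps$ at some time, then $q$ blows up in finite
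time, forwards or backwards according to its sign. Since $q$ is defined on $\R$, it is
uniformly bounded. Integrating~(\ref{Eq_Riccati}) and using~(\ref{Eq_Space}) again, we
bound $v$ in $L^2_1([t,t+1]\times Y)$. The same argument applies to $\alpha$, with $1$ in
place of $Q$ and $*d$ in place of both $\cA$ and $D$.

The space $L^2_1([t,t+1]\times Y)$ embeds compactly in $C^0([t,t+1];L^2(Y))$. This gives a
subsequence converging as stated, whose time derivatives converge weakly. Pairing the
equations with any fixed eigenvector shows that the limit solves~(\ref{Eq_Flow}).
\end{proof}

Fix $R\ge R_0$. By the two lemmas, for all large $\nu$ and all $\sigma$, every trajectory
of $\Phi_{\nu,\sigma}$ that stays in the closed $L^2_6$--ball of radius $2R$ stays in the
open ball of radius $R$. Indeed, a sequence of counterexamples, translated in time, would
converge to a solution violating Lemma~\ref{Lem_Cylinder}. The larger ball is therefore
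an isolating neighbourhood. The case $\sigma=0$ justifies the following definition.

\begin{definition}
For large $\nu$ let $\mathcal I_\nu$ be the $\T$--equivariant Conley index of the ball of
radius $2R$ in $S_\nu$, for the downward gradient flow of $\cL|_{S_\nu}$ with respect to
the metric $\int_Yg$.
\end{definition}

Let $\mathcal I_\nu^{SW}(\s_j)$ be the Conley index of the $j$th factor of $\Phi_{\nu,1}$.
Denote by $E_\nu^-$ and $S_\nu^-$ the sums of the eigenspaces with eigenvalues in
$(-\nu,0]$. For a single $Spin^c$--structure Manolescu~\cite{Manolescu:03} defines the
formal desuspension\footnote{in~\cite{Manolescu:03} the projection in front of the
nonlinear terms is smoothed in $\nu$; for $\sigma=1$ the proof of Lemma~\ref{Lem_Approx}
applies along the straight line between the two projections, so the index is the same}
\begin{equation*}
SWF(Y,\s)=\Sigma^{-E_\nu^-\oplus S^-_\nu}\,\Sigma^{-\kappa\mathbb C}\,
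\mathcal I^{SW}_\nu(\s),
\end{equation*}
where $\kappa\in\mathbb Q$ is his correction term, a combination of eta invariants. He
proves that its $S^1$--equivariant stable homotopy type depends only on $(Y,\s)$. Lidman
and Manolescu~\cite[Theorem~1.2.1]{LM} prove that its reduced Borel homology is isomorphic,
as a graded $\mathbb Z[U]$--module, to the monopole Floer homology $\check{HM}_*(Y,\s)$
of~\cite{KM}.

\begin{theorem}\label{Thm_Floer}
For all large $\nu$ there is a $\T$--equivariant homotopy equivalence
\begin{equation}\label{Eq_Floer}
\Sigma^{E_\nu^-}\mathcal I_\nu\simeq
\mathcal I^{SW}_\nu(\s_1)\wedge\dots\wedge\mathcal I^{SW}_\nu(\s_n).
\end{equation}
In particular, for the Taub--NUT fibre
\begin{equation*}
\Sigma^{-S_\nu^-}\,\Sigma^{-\kappa\mathbb C}\,\mathcal I_\nu\cong SWF(Y,\s).
\end{equation*}
This Floer homotopy type is independent of the metric, $B$, $\la$, $R$ and $\nu$, and its
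reduced Borel homology is $\check{HM}_*(Y,\s)$. If $\s$ is a spin structure and $B=B_0$ is
the spin connection, the equivalence is $Pin(2)$--equivariant.
\end{theorem}

\begin{proof}
One ball is an isolating neighbourhood for all the flows $\Phi_{\nu,\sigma}$. By the
continuation property its equivariant Conley index does not depend on $\sigma$. The index
of a product flow is the smash product of the indices. For $\sigma=1$ this gives the right
hand side of~(\ref{Eq_Floer}). For $\sigma=0$ it gives the left hand side, because
$\dot\alpha=-*d\alpha$ is hyperbolic with unstable space $E_\nu^-$.

In the spin case the quaternionic structure $\jmath$ of the spinor bundle commutes with
$I_a$ and $\nabla$ and anticommutes with $i$. Hence $K(\jmath\psi)=-\jmath K(\psi)$ and
$m(\jmath\psi)=-m(\psi)$, while $N$, $Q$ and $\Om_a$ are conjugated by $\jmath$. So all the
flows commute with $(\alpha,\psi)\mapsto(-\alpha,\jmath\psi)$.
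\end{proof}

\textbf{The number of harmonic spinors.} Let $n=1$. Call $\cL$ \textit{nondegenerate} if
$\ker D_B=0$ and the kernel of the Hessian at every critical point $\psi\ne0$ is spanned by
$i\psi$. For a $\mathbb Q[U]$--module $H$ put $H_{red}=H/\bigcap_lU^lH$. Applied to
$\check{HM}_*(Y,\s)\otimes\mathbb Q$ this gives the reduced monopole Floer homology
$HM_{red}(Y,\s)$.

\begin{corollary}\label{Cor_Arnold}
If $\cL$ is nondegenerate, the nonzero harmonic spinors of the Taub--NUT bundle form
finitely many $S^1$--orbits, and their number is at least $\dim HM_{red}(Y,\s)$.
\end{corollary}

\begin{proof}
The critical set is compact by Lemma~\ref{Lem_Cylinder}, and nondegenerate orbits are
isolated. Let $r$ be the number of nonzero critical orbits. By Lemma~\ref{Lem_Approx},
critical points of $\cL|_{S_\nu}$ in the ball of radius $2R$ subconverge to critical points
of $\cL$ as $\nu\to\infty$.

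We claim that for large $\nu$ at most one critical orbit of $\cL|_{S_\nu}$ lies near each
critical orbit of $\cL$, and that it is nondegenerate. Suppose that critical points
$\psi_\nu$ and $\psi_\nu'$ on different orbits converge to $\psi$. Rotate $\psi'_\nu$ so
that it is $L^2$--closest to $\psi_\nu$, and let $w_\nu$ be their difference, normalized in
$L^2$. Then $w_\nu\perp i\psi_\nu$ and $pJ_\nu w_\nu=0$, where $J_\nu$ is the average of the
Hessian of $\cL$ over the segment from $\psi_\nu$ to $\psi_\nu'$. A degenerate orbit also
gives such a $w_\nu$, with $J_\nu$ the Hessian at $\psi_\nu$. The Hessian differs from $\cA$
by a bounded operator, so~(\ref{Eq_Garding}) holds for $J_\nu$ and bounds $\|w_\nu\|_1$. A
subsequence converges in $L^2$ to a unit vector that is orthogonal to $i\psi$ and lies in
the kernel of the Hessian at $\psi$. This contradicts nondegeneracy, also when $\psi=0$.

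Ordering the critical orbits by their values, we obtain a filtration of $\mathcal I_\nu$.
One quotient is a representation sphere, and there are at most $r$ others, each of the
form $S^1_+\wedge S^d$. The rational Borel homology of $S^1_+\wedge S^d$ is
one--dimensional, so each such step raises $\dim H_{red}$ by at most one. The homology $H'$
preceding the sphere is finite--dimensional, and $U$ is surjective on the homology $H''$ of
the sphere. The connecting map therefore vanishes, and we get an exact sequence
$0\to H'\to H\to H''\to0$. Here $\bigcap U^lH$ maps onto $H''$, so
$\dim H_{red}\le\dim H'=\dim H'_{red}$. Thus the reduced part of the homology of
$\mathcal I_\nu$ has dimension at most $r$, and Theorem~\ref{Thm_Floer} applies.
\end{proof}

\begin{corollary}\label{Cor_Question}
If $HM_{red}(Y,\s)\ne0$, then for every metric and connection with $\ker D_B=0$ and every
$\la>0$ the Taub--NUT bundle has a nonzero harmonic spinor.
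\end{corollary}

\begin{proof}
Otherwise $\cL$ is nondegenerate with $r=0$.
\end{proof}

\begin{example}
The Brieskorn sphere $\Sigma(2,3,7)$ has reduced Floer homology of rank one; see~\cite{OS}
and the comparison with Heegaard Floer homology in~\cite[Section~1.2]{LM}. For a generic
metric its spin Dirac operator has no kernel~\cite{Maier}. For such a metric the only
harmonic spinor of the flat bundle is zero, whereas the Taub--NUT bundle built from the
same spin structure has a nonzero one. This answers~\cite[Question~1.15]{ES} in the
negative.
\end{example}

\end{document}
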